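\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bd}{\mathbf d}

\title[Two-point correlations in progressions]{A Bombieri--Vinogradov theorem for two-point correlations of multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

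\begin{document}
\maketitle

\begin{abstract}
We show that the sequence $\mu(n)\mu(n+h)$ has a positive level of distribution. There is an absolute $\delta>0$ such that the two-point Chowla conjecture holds in a prescribed residue class $b\notin\{0,-h\}$ for almost all moduli in each dyadic range below $x^{\delta}$. For prime moduli we obtain equidistribution in all classes $b\not\equiv0,-h$ simultaneously, and this holds for $f(n)g(n+h)$ with arbitrary bounded multiplicative $f$ and $g$. The proof also gives a two-point version of the Daboussi--K\'atai--Bourgain--Sarnak--Ziegler orthogonality criterion, which applies to every uniquely ergodic model of a generic measure-preserving transformation.
\end{abstract}

\section{Introduction}

Let $f,g:\N\to\C$ be multiplicative functions of modulus at most $1$, and fix $h\geq1$. We study the correlations
\[
E(q,b):=\sum_{\substack{n\leq x\\ n\equiv b\ (\mathrm{mod}\ q)}}f(n)g(n+h)
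\]
when the modulus $q$ is as large as a power of $x$.

Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR} proved Sarnak's conjecture for a large class of rigid systems. Their arithmetic input is a version of the theorem of Matom\"aki and Radziwi\l\l\ \cite{MR} along progressions, with moduli $q\leq(\log x)^A$ subject to a condition on $\sum_{p\mid q}1/p$. Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} reached much larger moduli. These are statements about most progressions of a given modulus, and they amount to bounds for two-point correlations on average over the shift.

Individual correlations were first estimated in logarithmic average, by Tao \cite{Tao}, Helfgott and Radziwi\l\l\ \cite{HR}, and Pilatte \cite{Pil}. Ordinary averages were recently treated by OpenAI. Call $f$ {\em non-pretentious} if, for each Dirichlet character $\chi$,
\[
\inf_{|t|\leq X}\sum_{p\leq X}\frac{1-\operatorname{Re}f(p)\overline{\chi(p)}p^{-it}}p\to\infty\qquad\text{as }X\to\infty.
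\]
The M\"obius function $\mu$ and the Liouville function $\lambda$ are non-pretentious. By \cite[Theorem 1.1 and Corollary 1.3]{O1}, if $f$ or $g$ is non-pretentious, then
\begin{equation}\label{fixed}
E(q,b)=o(x)\quad\text{for every {\bf fixed} $q$ and $b$},
\end{equation}
and for $f=g=\lambda$ one saves a fixed power of $\log x$. Lichtman \cite{Li} has raised that power to $1-\varepsilon$ for $q=1$.

The estimate \eqref{fixed} settles M\"obius disjointness for all rigid systems, because their spectrum is singular. It leaves open the dependence on the modulus. Tao and Ter\"av\"ainen \cite{TT} allow slowly growing moduli, outside an exceptional set of scales. The large sieve handles large moduli, but only for most residue classes. As far as we know, no previous result gives cancellation in a prescribed class when $q$ is a power of $x$.

Our first theorem does so for almost all $q$. Below, $\delta$ and $\kappa$ denote positive absolute constants, and $\kappa$ may decrease from line to line.

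\begin{Th}\label{t:all}
Let $b\notin\{0,-h\}$ be a fixed integer. Uniformly for $1\leq Q\leq x^{\delta}$,
\[
\sum_{Q<q\leq2Q}\Big|\sum_{\substack{n\leq x\\ n\equiv b\ (\mathrm{mod}\ q)}}\mu(n)\mu(n+h)\Big|=o(x).
\]
The same holds for $f(n)g(n+h)$ whenever \eqref{fixed} holds. If the outer sum is restricted to $q$ coprime to $b(b+h)$, then the estimate is uniform in $b\in\Z$.
\end{Th}

For prime moduli we can take the worst residue class, and no hypothesis on $f$ or $g$ is needed.

\begin{Th}\label{t:prime}
For all multiplicative $f,g$ of modulus at most $1$ and all $2\leq Q\leq x^\delta$,
\[
\sum_{\substack{Q<q\leq2Q\\ q\text{ prime}}}\ \max_{b\not\equiv0,-h\ (\mathrm{mod}\ q)}\Big|E(q,b)-\frac1q\sum_{n\leq x}f(n)g(n+h)\Big|\ll_h\frac{x}{(\log Q)^{1+\kappa}}.
\]
\end{Th}

The trivial bound is $x/\log Q$. The two excluded classes are true exceptions. For instance, the estimate fails at $b=0$ if $g=1$ and $f$ is the completely multiplicative function equal to $-1$ on the primes in $(Q,2Q]$ and to $1$ on all other primes. Markov's inequality and the bound of \cite{O1} for $\lambda$ give the following.

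\begin{Cor}
Let $2\leq Q\leq x^\delta$. For all but $O_h(Q(\log Q)^{-1-\kappa})$ primes $q\in(Q,2Q]$, and for {\bf every} $b\not\equiv0,-h\pmod q$,
\[
\sum_{\substack{n\leq x\\ n\equiv b\ (\mathrm{mod}\ q)}}\lambda(n)\lambda(n+h)\ll_h\frac{x}{q(\log Q)^{\kappa}}.
\]
\end{Cor}

For a single multiplicative function, theorems of this type are due to Green \cite{Gr} and to Granville and Shao \cite{GS}. There the bilinear structure of $f$ can be used directly, as in the criterion of Daboussi, K\'atai and Bourgain--Sarnak--Ziegler \cite{Ka,BSZ}. The product $f(n)g(n+h)$ has no such structure, but our proof shows that the criterion still has an analogue.

\begin{Th}\label{t:crit}
There is an absolute constant $K$ with the following property. Let $\gamma:\N\to\C$ be bounded. Suppose that
\[
\frac1X\sum_{n\leq X}\prod_{i=1}^r\gamma_i(k_in+l_i)\to0
\]
whenever $2\leq r\leq K$, $\gamma_i\in\{\gamma,\overline\gamma\}$, $k_i\geq1$, $l_i\geq0$ and $k_1\notin\{k_2,\dots,k_r\}$. Then $\sum_{n\leq x}\gamma(n)f(n)g(n+h)=o(x)$ for all multiplicative $f,g$ of modulus at most $1$ and all $h\geq1$.
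\end{Th}

\begin{Cor}\label{c:dyn}
Let $(X,T)$ be uniquely ergodic, with a totally ergodic invariant measure $\nu$. Suppose that the only joining of any finite family of distinct positive powers of $T$ is the product measure. Then, for all $f,g,h$ as above, all $\xi\in X$ and all $\varphi\in C(X)$ with $\int\varphi\,d\nu=0$,
\[
\frac1x\sum_{n\leq x}\varphi(T^n\xi)f(n)g(n+h)\to0 .
\]
\end{Cor}

By the spectral disjointness theorem of del Junco and Lema\'nczyk \cite{dJL}, this applies to all uniquely ergodic models of a generic (hence rigid) automorphism. For logarithmic averages, Frantzikinakis and Host \cite{FH} proved such orthogonality for a much wider class of systems.

Let us describe the method. We regard each pair $(m,m+h)$ as an edge, and we identify integers that differ only in certain small prime factors. Repeated use of Cauchy--Schwarz glues edges into paths of bounded length $N$. The basic substitution, \eqref{glue} below, is taken from OpenAI's proof of the joint Dickman law \cite{O2}, where it is used once. Attaching many auxiliary primes to a vertex is an idea found in \cite{O1} and in the determinant method described in \cite{Li}.

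What is new here is the iteration. We arrange that the endpoints of a path collect prime factors from all of its edges while staying close together. Very few integers have so many prime factors, so many paths share the same endpoints. A last application of Cauchy--Schwarz then removes $f$ and $g$ altogether. Only $2N$ congruence conditions remain, and they are easy to handle when $Q^{2N}$ is smaller than $x$. In the graph methods of \cite{HR,Pil,O1,Li} the length of the walks grows with $x$, which would not allow polynomial moduli in this last step.

The value of $\delta$ that we obtain is extremely small, and we have not tried to optimize it. We do not obtain the maximum over residue classes for composite moduli. Apart from \eqref{fixed}, the proofs of the three theorems use only the prime number theorem and standard sieve bounds.

\section{Removing the large primes from a modulus}

For a nonzero rational $n$ and a set $\cA$ of primes, put $n_{\cA}=\prod_{p\in\cA}p^{v_p(n)}$. We write $n_z$ when $\cA$ consists of all primes $p\leq z$, and $\Omega$ counts prime factors with multiplicity. Fix $w\geq1$, let $b$ be any integer, and abbreviate $E(q)=E(q,b)$.

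\begin{Def}\em
A modulus $q$ is {\em admissible} if no prime $p>w$ divides both $q$ and $b(b+h)$.
\end{Def}

Theorems \ref{t:all} and \ref{t:prime} follow from the next statement, which is proved in Section~\ref{s:main}.

\begin{Th}\label{t:main}
There is an absolute $\delta_0>0$ such that the following holds. Let $Y\geq2$, $z=\exp(Y^2)$ and $D=\exp(Y^{10})\leq x^{\delta_0}$. For every set $\cQ\subset[1,D]$ of admissible moduli,
\[
\sum_{q\in\cQ}\Big|E(q)-\frac{q_z}qE(q_z)\Big|\ll_{h,w}x\Big(Y^{-\kappa}\sum_{q\in\cQ}\frac1q+Y^{-20}\Big).
\]
\end{Th}

\subsection{Consequences for arithmetic progressions}
We take $\delta=\delta_0/2$.

\begin{proof}[Proof of Theorem \ref{t:prime}]
We may assume that $Q$ is large. By the Chinese remainder theorem, one integer $b$ attains the maximum for all the primes $q\in(Q,2Q]$. Apply Theorem \ref{t:main} with $Y^{10}=\log2Q$ and $w=1$. Then $q_z=1$ and $\sum1/q\ll1/\log Q$.
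\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
Take $w=|b(b+h)|$ if $b$ is fixed, and $w=1$ for the uniform statement. All sums over $q$ below run over the admissible $q\in(Q,2Q]$.

Fix a large $Y_*$. If $\log2Q\leq Y_*^{10}$, the claim follows from \eqref{fixed}. Otherwise put $Y_0=(\log2Q)^{1/10}$ and $Y_i=Y_{i-1}^{1/4}$, and let $I$ be the last index with $Y_I\geq Y_*$. Set
\[
z_i=\exp(Y_i^2),\qquad R_i(q)=\frac{q_{z_i}}qE(q_{z_i}).
\]
Note that $|R_i(q)|\leq2x/q$. Theorem \ref{t:main} gives $\sum_q|E(q)-R_0(q)|\ll xY_0^{-\kappa}$.

Let $1\leq i\leq I$, and write $q=dr$ with $d=q_{z_{i-1}}$. Then
\[
R_{i-1}(q)-R_i(q)=\frac1r\Big(E(d)-\frac{d_{z_i}}dE(d_{z_i})\Big).
\]
The mean value of $\log d$ is $O(Y_{i-1}^2)=O(Y_i^8)$. Hence the $q$ with $\log d>Y_i^{10}$ contribute $O(xY_i^{-2})$.

For any other $d$, the number $r$ lies in $(Q/d,2Q/d]$ and has no prime factor up to $z_{i-1}\leq Q/d$. The sieve gives $\sum_r1/r\ll Y_{i-1}^{-2}$. Since $\sum_d1/d\ll Y_{i-1}^2$, Theorem \ref{t:main} with $Y=Y_i$ yields
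\[
\sum_q|R_{i-1}(q)-R_i(q)|\ll xY_i^{-\kappa}.
\]
These bounds add up to $O(xY_*^{-\kappa})$.

Finally, $Y_I<Y_*^4$. The $q$ with $\log q_{z_I}>Y_*^9$ therefore contribute $O(x/Y_*)$ to $\sum_q|R_I(q)|$, and the others contribute $o(x)$ by \eqref{fixed}. Let $x\to\infty$ and then $Y_*\to\infty$.
\end{proof}

\section{Paths and the proof of Theorem \ref{t:main}}\label{s:main}

We may assume that $Y$ is large in terms of $h$ and $w$. Put
\[
L=\log Y,\qquad\theta=10^{-4},\qquad s=2\cdot10^7,\qquad\delta_0=(2^{s+1}+1)^{-1}.
\]
Implied constants, including those in $Y^{O(1)}$, may depend on $h$, $w$ and $s$. The exponents of $Y$ that matter for the choice of $s$ are written out.

We use three ranges of primes:
\begin{gather*}
\cB=\{p:Y^\theta<\log p\leq Y^{2\theta}\},\qquad \cR=\{p:Y^{2\theta}<\log p\leq Y^{100\theta}\},\\
\cT=\{p:Y^{200\theta}<\log p\leq Y\}.
\end{gather*}
Let $\cP$ be their union. The primes of $\cB$ will accumulate at the endpoints of a path. Those of $\cT$ and $\cR$ will keep the endpoints close together, at the first and at the later steps respectively. For $1\leq t\leq s+1$, let
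\[
\Lambda_t=Y^{\theta(100-25t/s)},\qquad \cR_t=\{p\in\cR:\log p\leq\Lambda_t\}.
\]
Let $\ell$ be the completely additive function with $\ell(p)=\lfloor L^2\log p\rfloor$. Finally, set $X_0=2x$, $J_0=1$, $M_0=Y^{500}$ and
\[
X_{t+1}=2M_tX_t,\qquad J_{t+1}=4M_tJ_t,\qquad M_{t+1}=J_{t+1}.
\]
Then $M_t=J_t\asymp Y^{250\cdot2^t}$ for $1\leq t\leq s$. In particular, every prime in $\cP$ exceeds $hJ_s$.

\subsection{Good integers}
We need the following form of the fundamental lemma of the sieve. Here $\E$ denotes the mean over a Haar-random profinite integer $n$.

\begin{Lemma}\label{l:sieve}
Let $\cA$ be a set of primes up to $z$, let $k=O(1)$, and let $\cA_1,\dots,\cA_k\subset\cA$. Let $\mathscr L_i(n)=(\alpha_in+\beta_i)/\delta_i$, where $\beta_i\in\Z$ and $\alpha_i,\delta_i\leq\exp(Y^3)$ are products of primes in $\cA$. Suppose that $|\Psi|\leq1$, that $\Psi(n)$ vanishes unless each $\mathscr L_i(n)$ is a nonzero integer with $\mathscr L_i(n)_{\cA_i}\leq\exp(Y^3)$, and that $\Psi(n)$ then depends only on the numbers $\mathscr L_i(n)_{\cA_i}$.

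If $I\subset[1,X]$ is an interval and $d\leq X/D$ has no prime factor in $\cA$, then for every $r$,
\[
\sum_{\substack{n\in I\\ n\equiv r\ (\mathrm{mod}\ d)}}\Psi(n)=\frac{|I|}d\,\E\Psi+O\Big(\frac Xde^{-Y^4}\Big).
\]
\end{Lemma}

\begin{proof}
Prescribe the numbers $\mathscr L_i(n)_{\cA_i}$, which can be done in at most $\exp(kY^3)$ ways. At the primes dividing them or dividing some $\alpha_i\delta_i$, this restricts $n$ to certain classes to a modulus of size $\exp(O(Y^3))$. At each other prime of $\cA$ it removes at most $k$ classes.

Apply the Bonferroni inequalities at order $T=\lceil Y^5\rceil$. The truncation error is $\ll (X/d)\,O(L)^T/T!$. The remainder terms total at most $\exp(O(Y^3))(kz)^T\leq\exp(Y^8)$. Both are $O((X/d)e^{-Y^5})$.
\end{proof}

The next lemma is a variant of the theorem of Maier and Tenenbaum \cite{MT} on close divisors. It is proved in the appendix.

\begin{Lemma}\label{l:MT}
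Fix $0<20\alpha\leq\alpha'<\alpha''\leq1$. Let $m,m'$ be independent random products of distinct primes with $Y^\alpha<\log p\leq Y^{\alpha''}$, each such prime occurring independently with probability $1/p$. Let $\tau$ be a random integer with $|\tau|\leq Y^{\alpha'}$. Suppose that the prime factors of $m,m'$ with $\log p>Y^{\alpha'}$ are independent of $\tau$ and the other prime factors, taken together.

Then, for some $\eta=\eta(\alpha,\alpha',\alpha'')>0$, with probability $1-O(Y^{-\eta})$ there are divisors $u\mid m$ and $v\mid m'$ with $u,v>1$ and $\ell(u)-\ell(v)=\tau$.
\end{Lemma}

\begin{Def}\em
An integer $m\geq1$ is {\em good} if the following two conditions hold.

(G1) Both $m_\cP$ and $(m+h)_\cP$ are squarefree. Each has at most $2L$ prime factors, at least $\theta L/2$ of which lie in $\cB$.

(G2) There are divisors $1<u_0\mid m_\cT$ and $v_0\mid(m+h)_\cT$, and for $1\leq t<s$ divisors $u_t\mid(m+h)_{\cR_t}$ and $v_t\mid m_{\cR_t}$, such that
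\begin{equation}\label{rel}
\ell(u_t)-\ell(v_t)=\lfloor L^2\log M_t\rfloor-\ell(m_{\cR_{t+1}})-\beta_t\qquad(0\leq t<s).
\end{equation}
Here $\beta_0=\ell(m_\cB)$, and $\beta_t=2^{t-1}\ell\big(m_\cB(m+h)_\cB\big)$ for $t\geq1$.
\end{Def}

For each good $m$ we fix a choice of $u_t(m)$ and $v_t(m)$ that depends only on $m_\cP$ and $(m+h)_\cP$.

\begin{Lemma}\label{l:good}
If $q\leq D$ is admissible, then all but $O(Y^{-\kappa}x/q)$ of the integers $m\leq x$ with $m\equiv b\pmod q$ are good.
\end{Lemma}

\begin{proof}
On this progression, no prime of $\cP$ that divides $q$ can divide $m(m+h)$. Apply Lemma \ref{l:sieve} with $\cA=\{p\in\cP:p\nmid q\}$. In the Haar model, the pair $(m_\cA,(m+h)_\cA)$ is within total variation distance $Y^{O(1)}e^{-Y^\theta}$ of a pair of independent products of primes from $\cP$, distributed as in Lemma \ref{l:MT}.

For that pair, (G1) holds with probability $1-O(Y^{-\kappa})$ by Chernoff's bound, since $\sum_{p\in\cP}1/p\leq L$ and $\sum_{p\in\cB}1/p=\theta L+o(1)$. Under (G1), the right side of \eqref{rel} is $O(L^3\Lambda_{t+1})$; we replace it by $0$ when it is larger. It depends only on primes with $\log p\leq\Lambda_{t+1}$.

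For $t=0$ apply Lemma \ref{l:MT} with $(\alpha,\alpha',\alpha'')=(200\theta,1/2,1)$. For $t\geq1$ apply it with $\alpha=2\theta$, $Y^{\alpha'}=(\Lambda_t\Lambda_{t+1})^{1/2}$ and $Y^{\alpha''}=\Lambda_t$.
\end{proof}

We divide the good $m\leq x$ into at most $Y$ {\em classes} according to the values of $\ell(m_\cB)$ and $\ell((m+h)_\cB)$. From now on $\cG$ is one such class.

\subsection{Paths}
A path has two endpoints $n,n'$, a gap $j$, and two terminal edges $m_-,m_+\in\cG$. A {\em path of level $0$} is an element $m\in\cG$, with
\[
n=m,\qquad n'=m+h,\qquad j=1,\qquad m_-=m_+=m.
\]
To a path of level $t<s$ we attach the numbers
\begin{equation}\label{ac}
a=n_\cB\,(m_+)_{\cR_{t+1}}\,u_t(m_-),\qquad c=v_t(m_-),
\end{equation}
and the {\em key} $\big(n/a,\ c,\ \ell((m_+)_{\cR_{t+2}})\big)$.

A {\em path of level $t+1$} is an ordered pair $(\pi_1,\pi_2)$ of paths of level $t$ that have the same key and satisfy $a_2j_1\neq a_1j_2$. Here the subscripts refer to the two halves. Its data are
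\begin{equation}\label{glue}
n=\frac{a_1n_2'}c,\qquad n'=\frac{a_2n_1'}c,\qquad j=\frac{a_2j_1-a_1j_2}c,
\end{equation}
together with $m_-=m_+(\pi_2)$ and $m_+=m_+(\pi_1)$.

\begin{Lemma}\label{l:path}
Consider a path of level $t\leq s$, and put $N=2^t$.

{\rm(i)} The numbers $n,n',j$ are integers with $1\leq n,n'\leq X_t$, $n'-n=jh$ and $0<|j|\leq J_t$. If $t<s$, then $a\mid n$, $c\mid n'$ and $M_t/2\leq a/c\leq2M_t$.

{\rm(ii)} The $N$ elements of $\cG$ forming the path can be listed as $m_1,\dots,m_N$ so that the following holds. There are rationals $V_0=n,V_1,\dots,V_N=n'$, and quotients $y_i$ of products of primes in $\cP$, with
\[
(V_{i-1},V_i)=\begin{cases}(y_im_i,\ y_i(m_i+h))&\text{if }i\equiv N\pmod2,\\ (y_i(m_i+h),\ y_im_i)&\text{otherwise.}\end{cases}
\]
Moreover, with $\psi_i=(V_{i-1}/y_i)_\cB$ and $\phi_i=(V_i/y_i)_\cB$,
\begin{equation}\label{atoms}
(y_i)_\cB=\prod_{k<i}\phi_k\prod_{k>i}\psi_k,\qquad(V_i)_\cB=\prod_{k\leq i}\phi_k\prod_{k>i}\psi_k.
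\end{equation}

{\rm(iii)} Each endpoint has at most $4L$ prime factors in $\cT$, at most $(4t+2)L$ in $\cR$, and between $N\theta L/2$ and $2NL$ in $\cB$.
\end{Lemma}

\begin{proof}
We use induction on $t$, proving in addition that for $t\geq1$,
\begin{equation}\label{inv}
\begin{gathered}
(m_-+h)_\cR\,(m_+)_{\cR_t}\mid n,\qquad(m_++h)_\cR\,(m_-)_{\cR_t}\mid n',\\
\ell((m_-)_{\cR_{t+1}})=\ell((m_+)_{\cR_{t+1}}).
\end{gathered}
\end{equation}
At level $0$, all claims except those about $a$ and $c$ are clear. Suppose they hold at some level $t<s$.

By \eqref{inv}, or directly if $t=0$, we have $a\mid n$ and $(m_++h)_\cR\,c\mid n'$. By (ii), $n_\cB=\prod_k\psi_k$. For $t\geq1$, half of the $\psi_k$ are of the form $m_\cB$ and half are of the form $(m+h)_\cB$, with $m\in\cG$. Hence $\ell(n_\cB)=\beta_t$ for every $t$. Now \eqref{rel} for $m_-$ and the last part of \eqref{inv} give
\[
\ell(a)-\ell(c)=\lfloor L^2\log M_t\rfloor.
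\]
Since $ac$ has $O(L)$ prime factors, $\log(a/c)=\log M_t+O(1/L)$. This proves the claims about $a$ and $c$.

Now let $(\pi_1,\pi_2)$ be a path of level $t+1$. Its endpoints are positive integers not exceeding $2M_tX_t$. From $n_1/a_1=n_2/a_2$ and $n_i'=n_i+j_ih$ we get $n'-n=jh$. As $c$ is coprime to $h$, the gap $j$ is an integer, and $|j|\leq4M_tJ_t$. The divisibilities in \eqref{inv} at level $t+1$ follow from \eqref{ac} and \eqref{glue}. The equality in \eqref{inv} is the equality of the last entries of the two keys.

For (ii), list the vertices of $\pi_2$ in reverse order and multiply them by $a_1/c$. Continue with the vertices of $\pi_1$ multiplied by $a_2/c$. The two lists meet because $a_1n_2=a_2n_1$. Formula \eqref{atoms} is preserved, since $c_\cB=1$ and $(a_i)_\cB$ is the product of all the $\psi_k$ of $\pi_i$.

For (iii), note that $a$ has at most $4L$ prime factors in $\cR$. It has at most $2L$ in $\cT$ if $t=0$, and none if $t\geq1$. The count in $\cB$ follows from \eqref{atoms} and (G1).
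\end{proof}

We call the $\phi_i$ and $\psi_i$ the {\em atoms} of the path. The sub-paths occurring in its construction, including the path itself, are its {\em nodes}.

The {\em shape} of a path consists of the numbers $(m_i)_\cP$ and $(m_i+h)_\cP$ and the gaps of all its nodes. There are at most $\exp(Y^2)$ shapes. The shape determines $a$ and $c$ at every node. It therefore determines the $y_i$, and the rationals $\varrho_i$ for which
\begin{equation}\label{forms}
y_im_i=n+\varrho_ih.
\end{equation}
These rationals have height $\exp(O(LY))$. The relations between consecutive edges in Lemma \ref{l:path}(ii) hold identically in $n$. So the paths of a given shape correspond exactly to those $n$ for which \eqref{forms} defines integers $m_i\in[1,x]$ with the prescribed values of $(m_i)_\cP$ and $(m_i+h)_\cP$.

There are only $Y^{O(1)}$ paths with given endpoints. Indeed, by Lemma \ref{l:path}(iii) there are $Y^{O(1)}$ choices for $a_1\mid n$, $a_2\mid n'$, $j_1$ and $j_2$. These determine $c$ and the endpoints of both halves, and we continue by induction.

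Call a set of paths of level $t$ {\em negligible} if its size is at most $X_tY^{O(1)}e^{-Y^\theta}$. Call a path {\em regular} if $n_\cB$ and $n'_\cB$ are squarefree. By the preceding bound, the irregular paths form a negligible set.

The endpoints have no common prime factor in $\cP$, because $n'-n=jh$. Hence the atoms of a regular path are pairwise coprime. By \eqref{atoms}, its vertices $V_i$ are distinct, and so are the numbers $y_i$.

\subsection{The Cauchy--Schwarz iteration}
Let $\gamma:\cG\to\C$. Put $\Gamma(m)=\gamma(m)$ at level $0$, and $\Gamma(\pi_1,\pi_2)=\Gamma(\pi_1)\overline{\Gamma(\pi_2)}$ at higher levels. Define
\[
\cD_t=\sum_{\sigma,\sigma'}\Big|\sum_{\pi,\pi'}\Gamma(\pi)\overline{\Gamma(\pi')}\Big|.
\]
The inner sum runs over paths $\pi,\pi'$ of level $t$ that have shapes $\sigma,\sigma'$ and the same endpoints.

\begin{Lemma}\label{l:CS}
Let $F,G:\N\to\C$ have modulus at most $1$, with $F(pn)=F(n)$ and $G(pn)=G(n)$ for all $p\in\cP$. If $\cD_t\ll X_tY^{200\cdot2^t}$ for $0\leq t\leq s$, then
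\[
\sum_{m\in\cG}F(m)G(m+h)\gamma(m)\ll xY^{-23}.
\]
\end{Lemma}

\begin{proof}
Let $\cS_0$ be the sum in question. For $t\geq1$ let $\cS_t=\sum_\pi\overline{G(n)}G(n')\Gamma(\pi)$, summed over paths of level $t$. Put $\varepsilon_t=|\cS_t|/X_t$.

Let $t<s$. The factor $F(n)$ or $\overline{G(n)}$ depends only on the key. In a key we have $n/a\leq2X_t/(cM_t)$, the reciprocals of the possible $c$ sum to at most $Y$, and the last entry is at most $Y$. So there are $O(Y^2X_t/M_t)$ keys.

Apply Cauchy--Schwarz over the keys and expand the square. By \eqref{glue} and the invariance of $G$, the pairs with $a_2j_1\neq a_1j_2$ contribute exactly $\cS_{t+1}$. For the other pairs, $a_1=a_2$ and $j_1=j_2$, because all prime factors of $a_1a_2$ exceed $J_t$. These pairs therefore have the same endpoints. For paths with the same endpoints, equality of keys depends only on the shapes. Hence they contribute at most $\cD_t$. Since $M_t\gg Y^{250\cdot2^t}$, we obtain
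\begin{equation}\label{rec}
\varepsilon_t^2\ll\frac{Y^2}{M_tX_t}\big(|\cS_{t+1}|+\cD_t\big)\ll Y^2\big(\varepsilon_{t+1}+Y^{-50\cdot2^t}\big).
\end{equation}

At level $s$, with $N=2^s$, each endpoint has at least $N\theta L/2$ prime factors in $\cB$. We have
\[
\sum_{n\leq X_s}N^{\Omega(n_\cB)}\leq X_s\prod_{p\in\cB}(1-N/p)^{-1}\ll X_sY^{N\theta}.
\]
So the number of possible endpoints is
\[
\ll X_sY^{N\theta(1-(s\log2)/2)}\leq X_sY^{-\theta sN/4}=X_sY^{-500N}.
\]
Cauchy--Schwarz over the pairs $(n,j)$ now gives
\[
|\cS_s|^2\ll J_sX_sY^{-500N}\cD_s\ll X_s^2Y^{-50N}.
\]
By \eqref{rec} and downward induction, $\varepsilon_t\ll Y^{2-25\cdot2^t}$ for all $t$. Take $t=0$.
\end{proof}

\subsection{Counting paths}
To use Lemma \ref{l:CS} we must count paths with a loss per edge that does not grow with the level.

\begin{Lemma}\label{l:count}
The number of paths of level $t\leq s$ is $O(X_tY^{23N})$, where $N=2^t$.
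\end{Lemma}

\begin{proof}
We may assume that $t\geq1$ and count only regular paths. The {\em frame} of such a path consists of its atoms, its gap, the numbers $(a_1)_\cR,(a_2)_\cR$ at every node of level at least $1$, and the pairs $(j_1,j_2)$ at every node of level at least $2$. We consider only frames that occur; there are at most $\exp(Y^2)$ of them.

At a node of level at least $2$, the numbers $a_1,a_2,c$ have no prime factors in $\cT$, and the frame determines them. Hence the frame determines the endpoints of all nodes of level at least $1$, as linear forms in $n$. We say that $n\leq X_t$ {\em fits} the frame if:
\begin{itemize}
\item all these endpoints are nonzero integers whose $(\cB\cup\cR)$-parts are at most $e^Y$;
\item $\prod\psi_i\mid n$ and $\prod\phi_i\mid n+jh$;
\item at each node of level $k\geq1$, the two endpoints have at most $6kL$ prime factors in $\cR$, and are divisible by $(a_1)_\cR$ and $(a_2)_\cR$ respectively.
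\end{itemize}
By Lemma \ref{l:path}, the left endpoint of a regular path fits its frame.

{\em Step 1: there are $O(J_tX_tY^{21N})$ pairs consisting of a frame and an integer fitting it.} The reciprocals of the possible values of an atom sum to at most $Y$. So the gap, the atoms and $n$ can be chosen in $O(J_tX_tY^{2N})$ ways.

We now descend through the nodes. At a node of level $k$, the $\cR$-parts of $a_1,a_2$ can be chosen in at most $2^{12kL}\leq Y^{9k}$ ways. Let $k\geq2$, and write $J=J_{k-1}=M_{k-1}$. Given $a_1,a_2$ and the gap $j$ of the node, \eqref{glue} shows that
\[
j\mid a_2j_1-a_1j_2,\qquad|j_2|\leq J,\qquad|a_2j_1-a_1j_2|\leq2|j|a_2/J.
\]
The first condition defines a lattice of determinant $|j|$. The other two define a symmetric convex region of area $8|j|$.

The number $e=\gcd(j_1,j_2)$ divides $cj$ and is coprime to $c$, so it divides $j$. Thus $(j_1,j_2)/e$ is a primitive vector of $\Z^2$ that lies in a lattice of determinant $|j|/e$ and in a symmetric convex region of area $8|j|/e^2$. There are $O(1)$ such vectors. Indeed, if they are collinear there are at most two, and otherwise the number of lattice points in the region is $O(\text{area}/\text{determinant})$.

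Summing over $e\mid j$, and using the divisor bound with $|j|\leq Y^{O(1)}$, we find at most $Y$ choices for $(j_1,j_2)$. There are $2^{t-k}$ nodes of level $k$, and $\sum_{k\geq1}(9k+1)2^{-k}=19$. This proves the claim.

{\em Step 2: completing a frame.} Given the frame and $n$, a path is determined by the $\cT$-parts of $a_1,a_2$ at the $N/2$ nodes of level $1$. These parts are squarefree, exceed $1$, and divide the respective endpoints of the node. They also satisfy
\begin{equation}\label{link}
j\mid a_2-a_1,\qquad|a_2-a_1|\leq2|j|\min(a_1,a_2)/M_0,\qquad1/4\leq a_1/a_2\leq4,
\end{equation}
where $j$ is the gap of the node. Let $\Psi(n)$ be the number of choices with these properties, provided that $n$ fits the frame and each of these endpoints has at most $4L$ prime factors in $\cT$. Otherwise let $\Psi(n)=0$. Then $\Psi\leq Y^{O(1)}$, and we estimate $\E\Psi$.

Up to factors composed of primes in $\cB\cup\cR$, the endpoints in question are $V_0,V_2,\dots,V_N$. They have the form $n+\varsigma h$, with distinct rationals $\varsigma$ of height $\exp(O(LY^{100\theta}))$. So they vanish at distinct classes modulo each $p\in\cT$.

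Condition on the components of $n$ outside $\cT$, and reveal the $\cT$-parts of $V_0,V_2,\dots$ in this order. At the node joining $V_{2i-2}$ to $V_{2i}$, the divisor attached to $V_{2i-2}$ can be chosen in at most $2^{4L}\leq Y^3$ ways. Given that choice, \eqref{link} confines the $\cT$-part $d$ of the other divisor to one class modulo $j$ and to an interval of length $4|j|Z/M_0$, with $d\geq Z/4$, for some $Z>0$. Since also $d>M_0$, we get $\sum1/d\ll1/M_0$. Each $d$ divides $V_{2i}$ with conditional probability $O(1/d)$.

It follows that $\E\Psi$ is $O((Y^3/M_0)^{N/2})$ times the Haar probability of fitting the frame. Apply Lemma \ref{l:sieve} both to $\Psi$ and to the indicator of fitting, and sum over the frames. By Step 1, the number of regular paths is
\[
\ll J_tX_tY^{21N}(Y^3/M_0)^{N/2}+X_t\ll X_tY^{23N},
\]
because $J_t\asymp M_0^{N/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
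For suitable $\epsilon_q$ of modulus at most $1$, the sum to be bounded equals
\[
\sum_{m\leq x}f(m)g(m+h)\sum_{q\in\cQ}\epsilon_q\one_{q_z\mid m-b}\Big(\one_{d\mid m-b}-\frac1d\Big),\qquad d=\frac q{q_z}.
\]
As in Green's work \cite{Gr}, we treat the inner sum as a single test function.

{\em Step 1: preparation.} The terms with $d=1$ vanish, and those with $d$ not squarefree contribute $O(xY^{10}/z)$. By Lemma \ref{l:good}, applied to $q$ and to $q_z$, the $m$ that are not good contribute $O(xY^{-\kappa}\sum_{q\in\cQ}1/q)$.

We also discard the $m$ for which $m-b$ has more than $100L$ prime factors up to $z$, including $m=b$. If such an $m$ satisfies $q\mid m-b$, then $(m-b)/q$ has a divisor $e=e_z$ with
\[
\Omega(e)=R:=\max(0,\lceil100L\rceil-\Omega(q)).
\]
The number of such $m\leq x$ is at most
\[
\sum_e\frac{2x}{qe}\ll\frac xq\Big(\frac23\Big)^R\prod_{p\leq z}\Big(1-\frac3{2p}\Big)^{-1}\ll\frac xq\Big(\frac32\Big)^{\Omega(q)}Y^{-37}.
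\]
We use this for both $q$ and $q_z$. Since $\sum_{q\leq D}(3/2)^{\Omega(q)}/q\ll Y^{15}$, the discarded $m$ contribute $O(xY^{-22})$.

Put $F(m)=f(m/m_\cP)$ and $G(m)=g(m/m_\cP)$. What remains is a sum, over at most $Y$ classes $\cG$, of expressions $\sum_{m\in\cG}F(m)G(m+h)\gamma(m)$ with
\[
\gamma(m)=\sum_dW_d(m)\Big(\one_{d\mid m-b}-\frac1d\Big).
\]
Here $d\in(1,D]$ is squarefree, is coprime to $b(b+h)$, and has no prime factor up to $z$. The weight $W_d(m)$ depends only on $m_\cP$, $(m+h)_\cP$ and $(m-b)_z$. It vanishes unless $(m-b)_z\leq z^{100L}$, and $|W_d(m)|\leq2^{100L}\leq Y^{70}$.

By Lemma \ref{l:CS}, it suffices to prove that $\cD_t\ll X_tY^{200N}$ for $t\leq s$, where $N=2^t$.

{\em Step 2: averaging over the moduli.} Fix two shapes. Index the $2N$ edges of the two paths by $i$, and write each $m_i$ as a linear form in $n$ by \eqref{forms}. The condition $d_i\mid m_i-b$ reads
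\[
n\equiv\xi_i:=y_ib-\varrho_ih\pmod{d_i}.
\]
For $\bd=(d_i)_{i\leq2N}$ put
\[
\mathfrak m(\bd)=\E\prod_i\Big(\one_{n\equiv\xi_i\,(d_i)}-\frac1{d_i}\Big),\qquad
\mathfrak m^+(\bd)=\E\prod_i\Big(\one_{n\equiv\xi_i\,(d_i)}+\frac1{d_i}\Big).
\]
Then $|\mathfrak m(\bd)|\leq\mathfrak m^+(\bd)\leq2^{2N}/\operatorname{lcm}(\bd)$, and so $\sum_\bd\mathfrak m^+(\bd)\leq Y^{O(1)}$.

We have $\operatorname{lcm}(\bd)\leq D^{2N}\leq x/D$. So Lemma \ref{l:sieve} applies to each class modulo $\operatorname{lcm}(\bd)$, with $\cA$ the set of primes up to $z$ and with the forms $m_i$, $m_i+h$, $m_i-b$. It allows us to replace the product of the $2N$ centered indicators by its mean $\mathfrak m(\bd)$. Summed over all shapes and all $\bd$, the errors are $O(X_t)$. Therefore
\begin{equation}\label{Dt}
\cD_t\ll X_t+Y^{140N}\sum_{\pi,\pi'}\sum_\bd|\mathfrak m(\bd)|,
\end{equation}
where $\pi,\pi'$ have the same endpoints. Irregular paths contribute $O(X_t)$ to the right side, so we assume that $\pi$ and $\pi'$ are regular.

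{\em Step 3: coincidences within one path.} Let $p\in(z,D]$ be a prime not dividing $b(b+h)$. Say that two edges $i,k$ are {\em aligned at $p$} if $\xi_i\equiv\xi_k\pmod p$. Say that a path is {\em self-aligned at $p$} if two of its edges are aligned at $p$. We claim that, for each $p$, the regular self-aligned paths form a negligible set.

Let $i<k$ be aligned edges of one path. Since $y_i\neq y_k$, the rational
\[
r=\frac{\varrho_i-\varrho_k}{y_i-y_k}
\]
is defined, has height $\exp(O(LY))$, and satisfies $rh\equiv b\pmod p$. As $p>\exp(Y^2)$, at most one rational of that height satisfies this congruence. Thus $r$ depends only on $p$. Also $r\neq0,-1$, because $p\nmid b(b+h)$.

By \eqref{forms}, $y_i(m_i-rh)=y_k(m_k-rh)$. Let $p'$ be a prime factor of $\phi_i$. By \eqref{atoms}, $v_{p'}(y_i)=0$ and $v_{p'}(y_k)=1$. This is impossible if $v_{p'}(r)<0$, and otherwise it gives $v_{p'}(m_i-rh)\geq1$. Since $p'$ divides $m_i$ or $m_i+h$, it divides the numerator of $r(r+1)$.

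Hence $n'$ has a prime factor in a subset of $\cB$ that depends only on $p$ and has at most $Y^2$ elements. The claim follows, as there are $Y^{O(1)}$ paths with given endpoints.

Call $\bd$ {\em proper} for $(\pi,\pi')$ if every prime $p$ that divides more than one $d_i$ has the following properties: it divides exactly two of them, one from each path; those two edges are aligned at $p$; and neither path is self-aligned at $p$.

If $\bd$ is not proper, then some prime $p$ divides two of the $d_i$, and either the two edges are not aligned at $p$ or one of the paths is self-aligned at $p$. In the first case, expanding the product shows that $\mathfrak m^+(\bd)\leq2^{2N}/(p\operatorname{lcm}(\bd))$. So the improper $\bd$ contribute at most
\[
Y^{O(1)}\Big(\frac1z+\sum_{p:\ \pi\text{ or }\pi'\text{ is self-aligned at }p}\frac1p\Big)
\]
to $\sum_\bd|\mathfrak m(\bd)|$. By the claim, their total contribution to \eqref{Dt} is $O(X_t)$.

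{\em Step 4: the first path determines the second.} Let $\bd$ be proper with $\mathfrak m(\bd)\neq0$. If some $d_i$ were coprime to all the others, then $\mathfrak m(\bd)$ would vanish. So for each edge $i$ of $\pi'$ there are a prime $p_i\mid d_i$ and an edge $k(i)$ of $\pi$, with $p_i\mid d_{k(i)}$, such that $i$ and $k(i)$ are aligned at $p_i$. The primes $p_i$ are distinct.

We claim that $\pi$, the map $k$ and the primes $p_i$ determine $\pi'$. They determine each class $\xi_i$ modulo $p_i$. Suppose that the vertex $V_{i-1}=n+\varsigma h$ of $\pi'$ is known, starting from $V_0=n$. According to the parity of $i$,
\[
\xi_i=y_ib-\varsigma h\qquad\text{or}\qquad\xi_i=y_i(b+h)-\varsigma h.
\]
Since $p_i\nmid b(b+h)$, this determines $y_i$ modulo $p_i$. In view of its height, $y_i$ itself is determined, and with it $m_i$ and $V_i$. The claim follows by induction on $i$.

Fix $\pi$, $k$ and the $p_i$. Any other prime factor of $\operatorname{lcm}(\bd)$ divides either one of the $2N$ moduli or one aligned pair of them. There are at most $N$ such pairs, because neither path is self-aligned at that prime. Thus the corresponding $\bd$ contribute
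\[
\ll\prod_i\frac1{p_i}\prod_{z<p\leq D}\Big(1+\frac{3N}p\Big)\ll Y^{24N}\prod_i\frac1{p_i}.
\]
Summing over $k$ and the $p_i$ gives $O(Y^{25N})$ for each $\pi$. By \eqref{Dt} and Lemma \ref{l:count},
\[
\cD_t\ll X_tY^{(140+25+23)N}\leq X_tY^{200N}.
\]
This completes the proof of Theorem \ref{t:main}.\qed

\section{Systems with disjoint powers. Proof of Theorem \ref{t:crit}}

\begin{proof}[Proof of Theorem \ref{t:crit}]
Take $K=2^{s+1}$ and assume that $|\gamma|\leq1$. Fix a large $Y$ and let $x\to\infty$. By Lemma \ref{l:good} with $q=1$, the integers that are not good contribute $O(xY^{-\kappa})$. On each class $\cG$ we apply Lemma \ref{l:CS}, with $F,G$ as above and with the weight $\gamma(m)f(m_\cP)g((m+h)_\cP)$.

We must bound $\cD_t$. There are finitely many pairs of shapes. For each pair, $n$ runs over finitely many arithmetic progressions, cut off at a point of size $\asymp_Yx$. Along each progression the $\cP$-parts are constant, and the $m_i$ are linear forms whose slopes are proportional to $1/y_i$.

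Irregular paths are negligible. In a regular path the $y_i$ are distinct. If two regular paths have different sets $\{y_i\}$, then some slope occurs exactly once, and their shapes contribute $o(x)$ by hypothesis.

On the other hand, $n$ and the ordered list of the $y_i$ determine a path, by Lemma \ref{l:path}(ii). So for each $\pi$ there are at most $N!$ paths $\pi'$ with the same endpoints and the same set $\{y_i\}$. Lemma \ref{l:count} now gives $\cD_t\ll X_tY^{23N}+o(x)$. Hence, by Lemma \ref{l:CS},
\[
\limsup_{x\to\infty}\frac1x\Big|\sum_{n\leq x}\gamma(n)f(n)g(n+h)\Big|\ll Y^{-\kappa},
\]
and $Y$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dyn}]
Total ergodicity implies that each $T^k$ with $k\geq1$ is uniquely ergodic. By the assumption on joinings, so is every finite product of distinct positive powers of $T$.

Put $\gamma(n)=\varphi(T^n\xi)$, and group together the factors with equal $k_i$ in the hypothesis of Theorem \ref{t:crit}. The average then converges to a product of integrals. The integral corresponding to $k_1$ is zero, so Theorem \ref{t:crit} applies.
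\end{proof}

\section{Appendix: Proof of Lemma \ref{l:MT}}

Attach the point $\ell(p)$ to each $p\mid m$, and the point $-\ell(p)$ to each $p\mid m'$. Up to an event of probability $O(\exp(-Y^\alpha))$, these points can be coupled with a Poisson process on $\Z$. By the prime number theorem, its intensity at $t$ is $(1+o(1))/|t|$ for $2^{k_0}<|t|\leq2^{k_2}$, where $2^{k_0}\asymp L^2Y^\alpha$ and $2^{k_2}\asymp L^2Y^{\alpha''}$. We ignore all other points.

Let $k_1$ be least with $2^{k_1}\geq L^2Y^{\alpha'}$. Let $\cF_k$ be the $\sigma$-algebra generated by the points with $|t|\leq2^k$, together with $\tau$ when $k\geq k_1$.

Let $\rho_k$ be the law of the sum of a uniformly random subset of the points with $|t|\leq2^k$, and let $\Sigma_k$ be its support. Put
\[
Z_k=2^{k/2}\|\rho_k\|_2,\qquad R_k=2^{-k}\sum_{|t|\leq2^k}|t|,\qquad U_k=Z_k+R_k,
\]
where the sum runs over the points of the process.

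The number $N_k$ of points with $2^k<|t|\leq2^{k+1}$ is Poisson with mean $2\log2+o(1)$. Given $N_k$, these points are independent, and each takes any given value with probability $O(2^{-k})$. Adding one such point $t$ changes $\|\rho\|_2^2$ into
\[
\tfrac12\|\rho\|_2^2+\tfrac12\sum_u\rho(u)\rho(u-t),
\]
and the last sum has mean $O(2^{-k})$. By iteration and Jensen's inequality,
\[
\E(Z_{k+1}\mid\cF_k,N_k)\leq2^{(1-N_k)/2}Z_k+O(1).
\]
Now $\E\,2^{(1-N_k)/2}=2^{\sqrt2-3/2}+o(1)<0.95$. Also $\E(R_{k+1}\mid\cF_k)\leq R_k/2+O(1)$. Hence there is an absolute $C\geq1$ such that
\begin{equation}\label{drift}
\E(U_{k+r}\mid\cF_k)\leq0.95^rU_k+C\qquad(k_0\leq k<k+r\leq k_2).
\end{equation}
We have $U_{k_0}=2^{k_0/2}$ and $0.95^{19}<1/2$. Since $\alpha'\geq20\alpha$, it follows that $\E U_{k_1}\ll1$.

Put $U=100C$, and fix $r$ with $2^r\geq100U$. For $k\geq k_1$, say that {\em trial $k$ succeeds} if there are points $t>0>t'$, with absolute values in $(2^k,2^{k+r}]$, such that $\tau-t-t'\in\Sigma_k$. A successful trial provides the required divisors $u$ and $v$.

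Suppose that $U_k\leq U$. Then $\Sigma_k\subset[-U2^k,U2^k]$ and $|\Sigma_k|\geq\|\rho_k\|_2^{-2}\geq2^k/U^2$. With probability $\gg1$ there is a point $t\in(2^{k+r-2},2^{k+r-1}]$. As $|\tau|\leq2^k$, the set $\tau-t-\Sigma_k$ then lies in $[-2^{k+r},-2^k)$, and it contains a point of the process with probability $\gg1$. So, given $\cF_k$, trial $k$ succeeds with probability at least some absolute $c_1>0$.

Run the trials $k=k_1,k_1+r,k_1+2r,\dots$ as long as $k+r\leq k_2$. Let $H_k=U_k+2C/c_1$ if all trials before $k$ have failed, and $H_k=0$ otherwise. On the event $H_k\neq0$, \eqref{drift} gives
\[
\E(H_{k+r}\mid\cF_k)\leq\begin{cases}0.96\,U_k+2C/c_1&\text{if }U_k>U,\\ 0.95\,U_k+(1-c_1/2)\,2C/c_1&\text{if }U_k\leq U.\end{cases}
\]
In both cases this is at most $(1-c_2)H_k$, for an absolute $c_2>0$. Since $\E H_{k_1}\ll1$, the probability that all trials fail is
\[
\ll(1-c_2)^{(k_2-k_1)/r}\ll Y^{-\eta}
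\]
for some $\eta>0$.\qed

\end{document}
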